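\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\E}{\mathbb{E}}
\newcommand{\vp}{\varphi}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title{Hessian bounds of K\"ahler potentials with pinched volume form}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that solutions of the complex Monge--Amp\`ere equation on a compact K\"ahler manifold belong to $W^{2,p}$, for an explicit $p>1$, whenever the density lies between two positive constants. Our range of $p$ does not depend on the geometry of the manifold, and we give models showing that it is sharp on complex surfaces. In particular, a continuous positive density gives a solution in $W^{2,p}$ for every finite $p$. The proof applies a level set analysis, resembling that of Fang and Lai for conic spheres, to a maximal function defined by an obstacle problem.
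\end{abstract}

\maketitle

\section{Introduction}

This paper estimates a K\"ahler metric in terms of pointwise bounds on its volume form.

We begin with some notation. Let $(M,\omega)$ be a compact connected K\"ahler manifold of complex dimension $n\geq2$, and let $d\mu=e^h\omega^n$ be a smooth volume form. We write $\omega_\vp=\omega+\ddb\vp$. For a function $f\geq0$ with $\int_Mf\,d\mu=\int_M\omega^n$, the complex Monge--Amp\`ere equation is
\begin{equation}\label{MA}
\omega_\vp^n=f\,d\mu,\qquad \omega_\vp\geq0,\qquad \sup_M\vp=0.
\end{equation}

If $f$ is smooth and positive, Yau~\cite{Y} proved that \eqref{MA} has a smooth solution with $\omega_\vp>0$. If $f$ is only measurable and $0\leq f\leq b$, the equation is understood in the sense of Bedford--Taylor~\cite{BT}. We shall use the following results of Ko\l odziej~\cite{K1,K2,K3}; see also~\cite{DDG}.
\begin{description}
\item[Existence] there is a unique continuous solution $\vp$;
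\item[Continuity] $\|\vp\|_{C^\sigma}\leq C_0$, where $\sigma\in(0,1)$ and $C_0$ depend only on $(M,\omega)$, $b$ and $\sup h$;
\item[Stability] if $0\leq f_l\leq b$ and $f_l\to f$ in $L^1$, then $\vp_l\to\vp$ uniformly.
\end{description}
These results leave open whether the current $\omega_\vp$ has a singular part.

From now on $0<a<b$ are fixed. Put
\[
P_*:=\frac{\sqrt b+\sqrt a}{\sqrt b-\sqrt a},\qquad
P:=\begin{cases}P_*, & n=2,\\[1mm]
\dfrac{\max\{b,\,4\sqrt{ab}\}}{b-a}, & n\geq3.\end{cases}
\]
Then $P>1$, and $P\to\infty$ as $b/a\to1$. Our main result bounds the second derivatives of $\vp$ without any regularity assumption on $f$.

\begin{thm}[Main theorem]\label{T1}
Let $f$ be measurable with $a\leq f\leq b$, and let $\vp$ solve \eqref{MA}. Then for every $1<p<P$ we have $\vp\in W^{2,p}(M)$ and
\begin{equation}\label{main}
\|\vp\|_{W^{2,p}(M)}\leq C,
\end{equation}
where $C$ depends only on $(M,\omega)$, $a$, $b$, $p$ and $\|h\|_{C^2}$.
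\end{thm}

On the other hand, there are models which limit the exponent.

\begin{thm}\label{T2}
Let $M=\mathbb C^n/(\mathbb Z+i\mathbb Z)^n$, $\omega=i\sum dz_j\wedge d\bar z_j$ and $d\mu=(ab)^{-1/2}\omega^n$. For every $p>P_*$ there are smooth solutions $\vp_l$ of \eqref{MA}, with densities $a\leq f_l\leq b$, such that $\|\vp_l\|_{W^{2,p}}\to\infty$.
\end{thm}

The models are made of thin layers on which the density is close to one of its two extreme values.

\begin{rem}
Thus the threshold $P$ is optimal for $n=2$. For $n\geq3$ we do not determine the optimal threshold. Since $4\sqrt{ab}/(b-a)=P_*-1/P_*$, we have
\[
\max\{1,\,P_*-1/P_*\}\leq P\leq P_*.
\]
The gap $P_*-P$ therefore tends to zero both as $b/a\to1$ and as $b/a\to\infty$.
\end{rem}

Theorem~\ref{T1} also improves the convergence of potentials to convergence of metrics.

\begin{thm}\label{T3}
Suppose $a\leq f_l\leq b$ and $f_l\to f$ in $L^1$. Then the corresponding solutions of \eqref{MA} converge strongly in $W^{2,p}(M)$ for every $1<p<P$.
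\end{thm}

The question answered by Theorem~\ref{T1} comes from the real equation $\det D^2\psi=f$. For strictly convex solutions, Caffarelli~\cite{C} proved interior $W^{2,p}$ estimates for all $p$ when $f$ is positive and continuous, and $C^{2,\alpha}$ estimates when $f\in C^\alpha$. When $a\leq f\leq b$, De Philippis--Figalli~\cite{DF1} proved $W^{2,1}$ regularity. De Philippis--Figalli--Savin~\cite{DFS} and Schmidt~\cite{S} improved it to $W^{2,1+\ep}$. By examples of X.-J.~Wang~\cite{W1}, $\ep$ must tend to zero as $b/a\to\infty$. These estimates rest on the convexity of sections and on John's lemma, which are not available for plurisubharmonic functions.

The second order estimates that we know for the complex equation need further hypotheses. Chen--He~\cite{CH} bounded $\Delta\vp$ when $\log f\in W^{1,q}$ with $q>2n$. Chen--Cheng~\cite{CC} obtained $L^p$ bounds of $\Delta\vp$ from a bound of $\log f$ when the scalar curvature of $\omega_\vp$ is also controlled. For positive $f\in C^\alpha$, the $C^{2,\alpha}$ estimate was proved by Dinew--Zhang--Zhang~\cite{DZZ}, Y.~Wang~\cite{W2} and Li--Li--Zhang~\cite{LLZ}. They assume, respectively, that the solution is $C^{1,1}$, has bounded Laplacian, or is $C^{1,\beta}$ with $\beta$ close to $1$. Closest to Theorem~\ref{T1} is the interior $W^{2,p}$ estimate of Cheng--Xu~\cite{CX}, which concerns small perturbations of a smooth solution. To our knowledge, even $W^{2,1}$ regularity for \eqref{MA} was open under the sole assumption $a\leq f\leq b$.

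Since $d\mu$ is arbitrary, the main theorem contains the K\"ahler versions of Caffarelli's estimates. The second assertion below uses~\cite{LLZ}.

\begin{cor}\label{C1}
If $f$ is positive and continuous, then $\vp\in W^{2,p}(M)$ for all $p<\infty$, and hence $\vp\in C^{1,\beta}(M)$ for all $\beta<1$. If moreover $f\in C^\alpha(M)$ with $0<\alpha<1$, then $\vp\in C^{2,\alpha}(M)$.
\end{cor}

\begin{rem}
These statements have no purely local version. The function
\[
(1+|z_1|^2)\,|(z_2,\dots,z_n)|^{2-2/n}
\]
has smooth positive Monge--Amp\`ere density, but it is not in $W^{2,p}_{\rm loc}$ for $p\geq n(n-1)$; see~\cite{BD}.
\end{rem}

The proof has features in common with the work of Fang--Lai~\cite{FL} on conic spheres with curvature $a\leq K\leq b$. They attach three integrals $A$, $B$, $s$ to the superlevel sets of the conformal factor. They relate these by the divergence theorem, H\"older's inequality and the isoperimetric inequality. The curvature is never differentiated, and its bounds enter through an elementary extremal problem whose solution takes only the values $a$ and $b$.

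We borrow the notation $A$, $B$, $s$, and the bounds on $f$ enter much as those on $K$ do. There are two main differences. First, the level sets of $\tr_\omega\omega_\vp$ satisfy no useful identity. We use instead the level sets of a maximal function, which are the non-contact sets of a family of obstacle problems. This is a form of partial balayage~\cite{GS}, and it replaces the maximal function over sections used in~\cite{DF1}. Second, the part of the isoperimetric inequality is played by the Aubin--Yau inequality~\cite{A,Y}. We apply it to the solutions of the obstacle problems, whose trace is known, and read it as an estimate for their volume form.

Section 2 contains the proof of the main theorem for smooth data. In Section 3 we remove the smoothness assumption and prove the remaining statements.

\section{Proof of the main theorem}

We write $\Delta\psi=\tr_\omega(\ddb\psi)$, and $|\partial\psi|$ for the norm with respect to $\omega$. The same objects for another K\"ahler form $\chi$ carry the subscript $\chi$. Constants $C$ depend only on the data listed in Theorem~\ref{T1}.

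\begin{thm}\label{apriori}
Let $\vp$ be a smooth solution of \eqref{MA} with $a\leq f\leq b$, and let $S:=\tr_\omega\omega_\vp=n+\Delta\vp$. If $1<p<P$, then $\int_MS^p\,d\mu\leq C$.
\end{thm}

We first recall the computation of Aubin and Yau. Let $\chi$ be a K\"ahler form, $T=\tr_\omega\chi$ and $R=\tr_\chi\omega$, so that $TR\geq1$. At a given point, take normal coordinates for $\omega$ in which $\chi$ is diagonal with eigenvalues $\lambda_j$. Put
\begin{equation}\label{N}
N:=\sum_{j,k,l}\frac{|\partial_k\chi_{j\bar l}|^2}{\lambda_j\lambda_l}-\frac{|\partial T|^2_\chi}{T}.
\end{equation}
Since $\chi$ is closed, $\partial_jT=\sum_k\partial_k\chi_{j\bar k}$. The Cauchy--Schwarz inequality then gives $N\geq0$. Direct differentiation gives
\[
\Delta\log\frac{\chi^n}{\omega^n}=T\Delta_\chi\log T-N-\sum_{j,k}{\rm Rm}_{j\bar jk\bar k}\Big(\frac{\lambda_k}{\lambda_j}-1\Big),
\]
where ${\rm Rm}$ is the curvature tensor of $\omega$. Hence, for some $C_1=C_1(M,\omega)\geq0$,
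\begin{equation}\label{AY}
\Delta\log\frac{\chi^n}{\omega^n}\leq T\Delta_\chi\log T-N+C_1TR.
\end{equation}
We fix
\[
\kappa:=C_1+2\|\Delta h\|_\infty+1,\qquad H:=Se^{-\kappa\vp}.
\]
Then $H\geq S>0$ and $\int_MH\,d\mu\leq C$.

The proof of Theorem~\ref{apriori} takes the rest of this section.

\subsection{Level sets and related functions}

There is a constant $t_0\geq2n$, depending only on the data, such that for each $t\geq t_0$ some smooth function $\psi_t$ satisfies
\begin{equation}\label{barrier}
\vp\leq\psi_t\leq\vp+Ct^{-\sigma/2},\qquad n+\Delta\psi_t\leq te^{\kappa\psi_t}.
\end{equation}
Indeed, mollifying $\vp$ in charts at scale $r$ changes it by at most $Cr^\sigma$ and gives a Laplacian of size at most $Cr^{-2}$. We take $r$ to be a large multiple of $t^{-1/2}$ and add a constant. We also fix $t_1>\max\{t_0,\max H\}$. No constant $C$ will depend on $t_1$.

We construct the obstacle problem by penalization. For $\ep,\delta\in(0,1]$ and $v>0$, let
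\[
\theta(v):=(1-e^{-v/\ep})^\delta,\qquad \ell(v):=\log\theta(v).
\]
The parameter $\delta$ is fixed, and its value matters only in Section~\ref{surf}. Since $e^{\ell/\delta}$ is increasing and concave,
\begin{equation}\label{ell}
\ell'>0,\qquad \ell''\leq-(\ell')^2/\delta.
\end{equation}
For $t\in[t_0,t_1]$ consider the equation
\begin{equation}\label{pen}
n+\Delta w=te^{\kappa w}\,\theta(w-\vp),\qquad w>\vp.
\end{equation}
The constant $1$ is a supersolution. The function $\vp+c\ep$ is a subsolution if $c\in(0,1)$ satisfies $t_1e^\kappa(1-e^{-c})^\delta\leq\min S$. The right side of \eqref{pen} is strictly increasing in $w$. So there is a unique smooth solution $w=w_{t,\ep}$, and
\begin{equation}\label{bounds}
\vp+c\ep\leq w\leq1.
\end{equation}
It depends smoothly on $t$ by the implicit function theorem. We abbreviate
\[
v=w-\vp,\quad \theta=\theta(v),\quad U=te^{\kappa w},\quad T=n+\Delta w=U\theta,\quad V=T\ell'(v).
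\]
Then
\begin{equation}\label{grad}
t/C\leq U\leq Ct,\qquad |\Delta w|+|\partial w|^2\leq Ct,\qquad S/U\leq H/t.
\end{equation}
Here the gradient bound is the interior estimate for Poisson's equation on balls of radius comparable to $t^{-1/2}$.

Let $\zeta:=-t\,\partial_tw$. Differentiating \eqref{pen} and applying the maximum principle, we get
\begin{equation}\label{zeta}
-\Delta\zeta+(V+\kappa T)\zeta=T,\qquad 0\leq\zeta\leq1/\kappa,\qquad V\zeta=-Ut\,\partial_t\theta.
\end{equation}

\begin{lem}\label{limit}
As $\ep\to0$, the functions $w_{t,\ep}$ converge uniformly on $[t_0,t_1]\times M$. The limit $w_t$ is independent of $\delta$, is Lipschitz and non-increasing in $t$, and satisfies
\begin{equation}\label{small}
0\leq v_t:=w_t-\vp\leq Ct^{-\sigma/2}.
\end{equation}
Let $\Omega_t:=\{v_t>0\}$. For each $t$ we have $w_t\in W^{2,q}$ for all $q<\infty$, $w_{t,\ep}\to w_t$ strongly in $W^{2,2}$, and
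\begin{equation}\label{theta}
\theta\to\theta_t:=\begin{cases}1&\text{on }\Omega_t,\\ H/t&\text{on }M\setminus\Omega_t,\end{cases}\qquad\text{in }L^2(M).
\end{equation}
Finally, $\Omega_t$ is empty if $t\geq\max H$.
\end{lem}

\begin{proof}
Fix $t$. By \eqref{grad}, the family $w_{t,\ep}$ is bounded in every $W^{2,q}$. Any limit $w_t$ of a subsequence satisfies
\begin{equation}\label{obst}
w_t\geq\vp,\qquad n+\Delta w_t\leq U_t:=te^{\kappa w_t},\quad\text{with equality on }\{w_t>\vp\}.
\end{equation}
Suppose that $\psi\geq\vp$ lies in every $W^{2,q}$ and that $n+\Delta\psi\leq te^{\kappa\psi}$. Then $\Delta(w_t-\psi)>0$ almost everywhere on $\{w_t>\psi\}$. Integration against $(w_t-\psi)_+$ shows that $w_t\leq\psi$.

Hence \eqref{obst} has only one solution, and the whole family converges. The choice $\psi=\psi_t$ gives \eqref{small}. If $t\geq\max H$, we may choose $\psi=\vp$. The bounds on $\zeta$ give the monotonicity, the Lipschitz continuity and the uniformity in $t$.

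The second derivatives of $v_t$ vanish almost everywhere on $\{v_t=0\}$. Thus
\begin{equation}\label{lapv}
\Delta v_t=(U_t-S)\mathbf 1_{\Omega_t}.
\end{equation}
For $\ep>0$ we have $\Delta v=U\theta-S$ and $\int\theta(v)\Delta v\,\omega^n\leq0$. Therefore
\[
\int_M\frac{(\Delta v)^2}{U}\,\omega^n\leq-\int_M\frac SU\,\Delta v\,\omega^n\longrightarrow-\int_M\frac S{U_t}\,\Delta v_t\,\omega^n=\int_M\frac{(\Delta v_t)^2}{U_t}\,\omega^n.
\]
The last equality uses \eqref{lapv} and $\int\Delta v_t\,\omega^n=0$. So the weak convergence $\Delta v\to\Delta v_t$ in $L^2$ is strong. This gives the convergence in $W^{2,2}$ and \eqref{theta}.
\end{proof}

Define the maximal function
\[
u(x):=\sup\{t\geq t_0:\ x\in\Omega_t\},
\]
with $u=t_0$ outside $\Omega_{t_0}$. By Lemma~\ref{limit}, $u<t_1$ and $\Omega_t=\{u>t\}$. Since $\theta_t\leq1$ almost everywhere for each rational $t$, we have $H\leq u$ almost everywhere. Set
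\[
\eta:=H/u\in(0,1],
\]
and
\[
A(t):=\int_{\Omega_t}f\,d\mu,\qquad B(t):=\mu(\Omega_t),\qquad s(t):=\int_{\Omega_t}H\,d\mu.
\]

\begin{lem}\label{sB}
We have $|s(t)-tB(t)|\leq Ct^{1-\sigma/2}B(t)$.
\end{lem}

\begin{proof}
By \eqref{lapv} and integration by parts,
\[
B(t)-\frac1t\int_{\Omega_t}He^{-\kappa v_t}\,d\mu=\int_M\frac{e^h}{U_t}\,\Delta v_t\,\omega^n=\int_{\Omega_t}v_t\,\Delta\Big(\frac{e^h}{U_t}\Big)\omega^n.
\]
By \eqref{grad}, $|\Delta(e^h/U_t)|\leq C$. The claim now follows from \eqref{small}.
\end{proof}

\subsection{Positivity}

Let $w$ solve \eqref{pen}, and write
\[
\chi:=\omega+\ddb w,\qquad \chi^n=D\,d\mu.
\]
Note that $T=\tr_\omega\chi$. We shall show that $\chi$ is a K\"ahler form, although \eqref{pen} prescribes only its trace.

\begin{lem}\label{key}
Suppose $\chi>0$, and put
\[
Z:=\frac{e^h}{U}\,\frac\theta D,\qquad Z_0:=\frac{e^h}{U}\,\frac{S}{Uf},\qquad
\mathcal N:=N+|\ell''(v)|\big(T|\partial v|_\chi^2-|\partial v|^2\big).
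\]
Then $\mathcal N\geq0$ and, with $C_2=(n+1)\kappa$,
\begin{equation}\label{diff}
\Delta\log Z\geq(n-1)V\Big[\Big(\frac Z{Z_0}\Big)^{\frac1{n-1}}-1\Big]+T(R-C_2)+\mathcal N.
\end{equation}
\end{lem}

\begin{proof}
We have $\mathcal N\geq0$ because $\chi\leq T\omega$. Since $\log T=\log t+\kappa w+\ell(v)$ and $\ddb v=\chi-\omega_\vp$,
\begin{align*}
T\Delta_\chi\log T&=\kappa T(n-R)+V(n-\tr_\chi\omega_\vp)+T\ell''|\partial v|^2_\chi,\\
\Delta\,\ell(v)&=V(1-S/T)+\ell''|\partial v|^2.
\end{align*}
Moreover
\[
\log Z=2h+\ell(v)-\log U-\log(\chi^n/\omega^n),\qquad \Delta\log U\leq\kappa T.
\]
By \eqref{AY} and the choice of $\kappa$, it follows that
\[
\Delta\log Z\geq V\big(\tr_\chi\omega_\vp-S/T-(n-1)\big)+T(R-C_2)+\mathcal N.
\]

Let $\nu_1\leq\dots\leq\nu_n$ be the eigenvalues of $\omega_\vp$ with respect to $\chi$. The number $r=S/T$ lies in $[\nu_1,\nu_n]$, so $\nu_1+\nu_n-r\geq\nu_1\nu_n/r$. The arithmetic--geometric mean inequality for $n-1$ numbers gives
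\[
\tr_\chi\omega_\vp-r\geq(n-1)\Big(\frac{\nu_1\cdots\nu_n}{r}\Big)^{\frac1{n-1}}.
\]
Finally, $\nu_1\cdots\nu_n/r=fT/(DS)=Z/Z_0$.
\end{proof}

The next proof is a deformation argument of the kind used for convexity in~\cite{CF}.

\begin{lem}\label{pos}
We have $\chi>0$ for all $t$ and $\ep$.
\end{lem}

\begin{proof}
Fix $t$ and $\ep$. In \eqref{pen}, replace $\vp$ by $\tau\vp$ with $0\leq\tau\leq1$. Since $\tau\vp\leq0$ and $\omega_{\tau\vp}>0$, there is again a unique solution, and it depends continuously on $\tau$ in $C^2$. Lemma~\ref{key} applies to it, with $S$ and $f$ computed from $\tau\vp$. The set of $\tau$ for which $\chi>0$ is open. It contains $0$, where the solution is constant.

For $\tau$ in this set, consider a maximum point of $Z$. By \eqref{diff}, either $Z\leq Z_0$ or $R\leq C_2$ at that point. In the second case all $\lambda_j\geq1/C_2$ there. In both cases $\max Z$ is bounded independently of $\tau$. Hence $D=e^h\theta/(UZ)$ has a positive lower bound independent of $\tau$. The set is therefore closed, and it contains $\tau=1$.
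\end{proof}

Define $D_t$ almost everywhere by $(\omega+\ddb w_t)^n=D_t\,d\mu$. By Lemma~\ref{limit}, $D\to D_t$ in measure as $\ep\to0$, and $D_t=f$ almost everywhere outside $\Omega_t$. By Lemma~\ref{pos} and Stokes' theorem, $D>0$ and $\int D\,d\mu=\int f\,d\mu$. Fatou's lemma gives
\begin{equation}\label{mass}
D_t\geq0,\qquad \int_{\Omega_t}D_t\,d\mu\leq A(t).
\end{equation}

\subsection{An inequality for the level sets}

As in~\cite{FL}, a level set $\{u=t\}$ may have positive measure, and we do not know that $A$ and $B$ are absolutely continuous. For this reason we integrate in $t$ before letting $\ep\to0$. All integrals in $t$ are over $[t_0,t_1]$. Put
\[
J:=\int_{\Omega_{t_0}}u^p\,d\mu.
\]
By Fubini's theorem and H\"older's inequality,
\begin{equation}\label{lower}
\int t^{p-1-\sigma/2}B(t)\,dt\leq C\int_{\Omega_{t_0}}u^{p-\sigma/2}\,d\mu\leq CJ^{1-\frac\sigma{2p}}.
\end{equation}

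We need two limits as $\ep\to0$. First, $\zeta$ converges weakly-$*$ in $L^\infty([t_0,t_1]\times M)$ to $\zeta_t:=-t\,\partial_tv_t$. This function vanishes almost everywhere on $\{t\geq u(x)\}$. Integrating by parts in $t$ and using \eqref{small} and \eqref{lower}, we get
\begin{equation}\label{I}
I:=\iint t^{p-1}\zeta_t\,d\mu\,dt=\int_M\Big(t_0^pv_{t_0}+p\int t^{p-1}v_t\,dt\Big)d\mu\leq C\big(1+J^{1-\frac\sigma{2p}}\big).
\end{equation}

Second, for every $\gamma\in\mathbb R$,
\begin{equation}\label{jump}
\lim_{\ep\to0}\iint t^p\Big(\frac{tf}H\Big)^\gamma(-\partial_t\theta)\,d\mu\,dt
=\int_{\Omega_{t_0}}u^p(1-\eta)\Big(\frac f\eta\Big)^\gamma d\mu+L_\gamma,
\end{equation}
where
\[
L_\gamma:=\int t^{p-1}\int_{M\setminus\Omega_t}\Big(\frac Ht\Big)^{1-\gamma}f^\gamma\,d\mu\,dt
=\int t^{p-1}\int_{M\setminus\Omega_t}\theta_t^{1-\gamma}D_t^\gamma\,d\mu\,dt<\infty.
\]
To see this, integrate by parts in $t$, pass to the limit by \eqref{theta}, and integrate by parts back for each fixed $x$. If $x\in\Omega_{t_0}$, the function $t\mapsto\theta_t(x)$ equals $1$ for $t<u(x)$ and drops by $1-\eta(x)$ at $t=u(x)$. This gives the first term. For every $x$ it equals $H(x)/t$ when $t\geq u(x)$, which gives $L_\gamma$.

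\begin{lem}\label{ineq1}
We have
\[
\int t^{p-1}\frac{B(t)^2}{A(t)}\,dt\leq\int_{\Omega_{t_0}}u^p\,\frac{\eta(1-\eta)}f\,d\mu+CI,
\]
where $B^2/A$ is read as $0$ when $\Omega_t$ is empty.
\end{lem}

\begin{proof}
We have $\Delta Z\geq Z\Delta\log Z$, and
\[
(n-1)Z\Big[\Big(\frac Z{Z_0}\Big)^{\frac1{n-1}}-1\Big]\geq Z\log\frac Z{Z_0}\geq Z-Z_0.
\]
So \eqref{diff} implies
\[
-\Delta Z+(V+\kappa T)Z\leq VZ_0+TZ(C_2+\kappa-R).
\]
At points where $R\leq C_2+\kappa$ we have $D\geq1/C$, and hence $TZ=e^h\theta^2/D\leq C$. Thus the last term is at most $C$ everywhere.

Multiply by $\zeta$ and integrate with respect to $\omega^n$. By \eqref{zeta} and \eqref{grad},
\[
\int_M\frac{\theta^2}D\,d\mu\leq\int_M(-t\,\partial_t\theta)\frac H{tf}\,d\mu+C\int_M\zeta\,d\mu.
\]
Now multiply by $t^{p-1}$, integrate in $t$, and let $\ep\to0$. We use Fatou's lemma on the left and \eqref{jump} with $\gamma=-1$ on the right. The term $L_{-1}$ appears on both sides and cancels, leaving
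\[
\int t^{p-1}\int_{\Omega_t}\frac{d\mu}{D_t}\,dt\leq\int_{\Omega_{t_0}}u^p\,\frac{\eta(1-\eta)}f\,d\mu+CI.
\]
By the Cauchy--Schwarz inequality and \eqref{mass}, $B(t)^2\leq A(t)\int_{\Omega_t}D_t^{-1}d\mu$.
\end{proof}

\subsection{A sharper inequality on surfaces}\label{surf}

So far the term $\mathcal N$ has been discarded. When $n=2$, it allows us to replace $D^{-1}$ by a power of $D$ close to the first. In this subsection constants may also depend on $\gamma$.

\begin{lem}\label{ineq2}
Let $n=2$ and $0<\gamma<1$. Then
\[
\int_{\Omega_{t_0}}u^p(1-\eta)\Big(\frac f\eta\Big)^\gamma d\mu\leq\int t^{p-1}A(t)^\gamma B(t)^{1-\gamma}\,dt+CI^{1-\gamma}J^\gamma.
\]
\end{lem}

\begin{proof}
Choose $\delta$ so small that $\gamma(1+\sqrt\delta)(1+2\sqrt\delta)\leq1$. By Lemma~\ref{limit}, this choice does not affect the quantities in the statement. Let $G:=\log(\chi^2/\omega^2)-\log T$. We claim that
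\begin{equation}\label{G}
|\partial G|^2\leq(1+2\sqrt\delta)\,\mathcal N+Ct.
\end{equation}

In the coordinates of \eqref{N}, put
\[
\rho=\frac{\lambda_2}T,\qquad y=\frac{\partial_1\chi_{2\bar2}}{\lambda_2},\qquad \xi=\frac{\partial_1\chi_{1\bar1}}{\lambda_1}-y.
\]
Then
\[
\partial_1\log T=y+(1-\rho)\xi,\qquad \partial_1G=y+\rho\xi.
\]
Let $N_1$ be the sum of the terms of \eqref{N} containing $\partial_1\chi_{1\bar1}$, $\partial_1\chi_{2\bar2}$, $\partial_2\chi_{1\bar2}$ and $\partial_1T$. Since $\partial_2\chi_{1\bar2}=\partial_1\chi_{2\bar2}$,
\[
N_1=|y+\xi|^2+|y|^2+\frac\rho{1-\rho}|y|^2-\frac{|y+(1-\rho)\xi|^2}{1-\rho}=|y|^2+\rho|\xi|^2.
\]
By \eqref{ell},
\[
N_1':=|\ell''|\Big(\frac T{\lambda_1}-1\Big)|\partial_1v|^2\geq\frac\rho\delta\,|\ell'\partial_1v|^2.
\]
Define $N_2$ and $N_2'$ by exchanging the indices. No term is used twice, so
\[
\mathcal N\geq N_1+N_1'+N_2+N_2'.
\]
We have ${\rm Re}(y\bar\xi)\leq|\partial_1\log T|\,|\xi|$ and $\partial_1\log T=\ell'\partial_1v+\kappa\,\partial_1w$. Together with \eqref{grad}, this gives
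\begin{align*}
|\partial_1G|^2&\leq N_1+2\rho\,|\partial_1\log T|\,|\xi|
\leq N_1+2\Big(\sqrt{\delta N_1'}+C\sqrt t\Big)\sqrt{N_1}\\
&\leq(1+2\sqrt\delta)(N_1+N_1')+Ct.
\end{align*}
Adding the same estimate for $\partial_2G$ proves \eqref{G}.

Now set
\[
\Phi:=\frac{e^h}U\Big(\frac D\theta\Big)^\gamma,\qquad \Phi_0:=\frac{e^h}U\Big(\frac{Uf}S\Big)^\gamma.
\]
Then $\Phi_0/\Phi=(Z/Z_0)^\gamma$ and
\[
\log\Phi=-\gamma\log Z+(1+\gamma)(h-\log U)=\gamma G+(1-\gamma)(h-\log U).
\]
The first expression, with \eqref{diff} and \eqref{grad}, gives
\[
\Delta\log\Phi\leq-\gamma V\Big(\frac Z{Z_0}-1\Big)-\gamma\mathcal N+Ct\leq V\Big(1-\frac{\Phi_0}\Phi\Big)-\gamma\mathcal N+Ct.
\]
The second expression, with \eqref{G} and the choice of $\delta$, gives
\[
|\partial\log\Phi|^2\leq\gamma^2(1+\sqrt\delta)|\partial G|^2+Ct\leq\gamma\mathcal N+Ct.
\]
Adding these, we obtain $-\Delta\Phi+V\Phi\geq V\Phi_0-Ct\,\Phi$. We multiply by $\zeta$ and use \eqref{zeta} and \eqref{grad} as before:
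\[
\int_M\theta^{1-\gamma}D^\gamma\,d\mu\geq\int_M(-t\,\partial_t\theta)\Big(\frac{tf}H\Big)^\gamma d\mu-C\int_M\zeta\Big(\frac D\theta\Big)^\gamma d\mu.
\]

By \eqref{bounds}, $\theta$ has a positive lower bound independent of $t$ and $\ep$. Also $D^\gamma$ is bounded in $L^{1/\gamma}(M)$. Hence $\theta^{1-\gamma}D^\gamma$ and $(D/\theta)^\gamma$ converge strongly in $L^1([t_0,t_1]\times M)$. Multiply by $t^{p-1}$, integrate, and let $\ep\to0$. After cancelling $L_\gamma$ we get
\[
\int_{\Omega_{t_0}}u^p(1-\eta)\Big(\frac f\eta\Big)^\gamma d\mu\leq\int t^{p-1}\int_{\Omega_t}(1+C\zeta_t)D_t^\gamma\,d\mu\,dt.
\]
The lemma follows from H\"older's inequality, \eqref{mass}, and the bounds $\zeta_t\leq1/\kappa$ and $\int t^{p-1}A\,dt\leq CJ$.
\end{proof}

\subsection{An extremal problem}

The exponent $P$ comes from the following elementary lemma.

\begin{lem}\label{extr}
Let $f\in[a,b]$ and $\eta\in[0,1]$ be random variables with $\E(1-\eta)=1/p$.
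\begin{enumerate}
\item If $\E f\cdot\E\big[\eta(1-\eta)/f\big]\geq1/p$, then $p\geq\max\{b,4\sqrt{ab}\}/(b-a)$.
\item If $\E\big[f(1-\eta)/\eta\big]\leq\E f/p$, then $p\geq P_*$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $\xi=1-\eta$ and $r=f/\E f$. The hypothesis reads $\E[\xi(1-\xi)/r]\geq\E\xi=1/p$. Since $r\geq a/b$, Jensen's inequality gives
\[
\frac1p\leq\frac ba\cdot\frac1p\Big(1-\frac1p\Big),
\]
that is, $p\geq b/(b-a)$.

Completing the square, we may also write the hypothesis as
\[
\E\Big[\frac1r\Big(\xi-\frac{1-r}2\Big)^2\Big]\leq\E\Big[\frac{(1-r)^2}{4r}\Big]=\frac{\E f\cdot\E(1/f)-1}4.
\]
Since $\E r=1$, the left side is at least $(\E\xi)^2=p^{-2}$ by the Cauchy--Schwarz inequality. From $f+ab/f\leq a+b$ we get Kantorovich's inequality $\E f\cdot\E(1/f)\leq(a+b)^2/(4ab)$. Thus $p^{-2}\leq(b-a)^2/(16ab)$.

(2) The hypothesis gives $\E(f/\eta)\leq(1+1/p)\E f$. Hence
\[
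(\E\sqrt f)^2\leq\E(f/\eta)\,\E\eta\leq(1-p^{-2})\,\E f.
\]
On the other hand, $(\sqrt f-\sqrt a)(\sqrt b-\sqrt f)\geq0$ implies
\[
(\sqrt a+\sqrt b)^2(\E\sqrt f)^2\geq(\E f+\sqrt{ab})^2\geq4\sqrt{ab}\;\E f.
\]
Therefore $1-p^{-2}\geq4\sqrt{ab}/(\sqrt a+\sqrt b)^2=1-P_*^{-2}$.
\end{proof}

Equality in (2) forces $f$ to take only the values $a$ and $b$. This is the pattern of the models in Theorem~\ref{T2}.

\subsection{Proof of Theorem~\ref{apriori}}

Since $S\leq H\leq u$, it is enough to bound $J$. Suppose that $J\to\infty$ along a sequence of smooth solutions, with $(M,\omega)$, $a$, $b$, $p$ fixed and $\|h\|_{C^2}$ bounded. For each solution, regard $(f,\eta)$ as a random variable with respect to the probability measure $J^{-1}u^p\,d\mu$ on $\Omega_{t_0}$. Along a subsequence, the laws converge weakly to a probability measure on $[a,b]\times[0,1]$. Let $\E$ be the expectation for this limit.

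By Fubini's theorem,
\[
\frac1J\int t^{p-1}B\,dt\to\frac1p,\qquad
\frac1J\int t^{p-1}A\,dt\to\frac{\E f}p,\qquad
\frac1J\int t^{p-2}s\,dt\to\frac{\E\eta}{p-1}.
\]
By Lemma~\ref{sB} and \eqref{lower}, the first and third limits are equal. Hence
\[
\E(1-\eta)=1/p.
\]
By \eqref{I}, $I/J\to0$. The Cauchy--Schwarz inequality gives
\[
\Big(\int t^{p-1}B\,dt\Big)^2\leq\int t^{p-1}A\,dt\int t^{p-1}\frac{B^2}A\,dt,
\]
so Lemma~\ref{ineq1} yields
\[
\frac1{p\,\E f}\leq\E\Big[\frac{\eta(1-\eta)}f\Big].
\]
If $n\geq3$, Lemma~\ref{extr}(1) gives $p\geq P$, a contradiction.

Let $n=2$. The function $(1-\eta)(f/\eta)^\gamma$, with value $+\infty$ at $\eta=0$, is nonnegative and lower semicontinuous. Lemma~\ref{ineq2} and H\"older's inequality therefore give
\[
\E\big[(1-\eta)(f/\eta)^\gamma\big]\leq(\E f)^\gamma/p\qquad\text{for every }\gamma\in(0,1).
\]
Let $\gamma\to1$ and use Fatou's lemma. Lemma~\ref{extr}(2) then gives $p\geq P_*=P$, again a contradiction. This proves Theorem~\ref{apriori}. \qed

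\section{Concluding proofs}

We now pass to measurable densities, derive the consequences stated in the introduction, and construct the models.

\begin{proof}[Proof of Theorem~\ref{T1}]
Apply to $f$ the heat semigroup of a Riemannian metric whose volume form is $d\mu$. This gives smooth functions $f_j\to f$ in $L^1$, with $a\leq f_j\leq b$ and $\int f_j\,d\mu=\int f\,d\mu$. By Yau's theorem the corresponding solutions $\vp_j$ are smooth. They satisfy \eqref{main} uniformly, by Theorem~\ref{apriori} and the Calder\'on--Zygmund estimate for $\Delta$. By stability, $\vp_j\to\vp$ uniformly. Hence $\vp_j\to\vp$ weakly in $W^{2,p}$, and $\vp$ satisfies \eqref{main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C1}]
Given $p$, choose $b>1$ with $b/(b-1)>p$. Choose a smooth function $h'$ with $1\leq fe^{-h'}\leq b$. Theorem~\ref{T1}, applied to the volume form $e^{h'}d\mu$, gives $\vp\in W^{2,p}$. Sobolev embedding gives $\vp\in C^{1,\beta}$ for all $\beta<1$.

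The theorem of Li--Li--Zhang~\cite{LLZ} provides $\beta_0(n,\alpha)<1$ with the following property. If a plurisubharmonic function $\psi\in C^{1,\beta}$, $\beta>\beta_0$, solves $\det\psi_{j\bar k}=g$ weakly, and $g\in C^\alpha$ is bounded below by a positive constant, then $\psi\in C^{2,\alpha}$ in the interior. We apply it to the local potentials of $\omega_\vp$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}]
We first check that the solution in Theorem~\ref{T1} satisfies \eqref{MA} pointwise almost everywhere. Mollify its local potentials. Their Hessians converge almost everywhere, and their Monge--Amp\`ere measures converge weakly~\cite{BT}. Fatou's lemma gives $\omega_\vp^n\leq f\,d\mu$ almost everywhere. The reverse inequality follows from the concavity of $\det^{1/n}$ and the weak convergence of the smooth solutions $\vp_j$ above.

Now let $p<q<P$. By Theorem~\ref{T1} and stability, $\vp_l\to\vp$ uniformly and weakly in $W^{2,q}$. The sets $E_k=\{k^{-1}\omega\leq\omega_\vp\leq k\omega\}$ exhaust $M$ up to a null set. If $\nu_1,\dots,\nu_n$ are the eigenvalues of $\omega_{\vp_l}$ with respect to $\omega_\vp$, then
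\[
\int_{E_k}\sum_j(\nu_j-1-\log\nu_j)\,d\mu=\int_{E_k}\Big(\tr_{\omega_\vp}\omega_{\vp_l}-n-\log\frac{f_l}f\Big)d\mu\to0.
\]
Hence $\omega_{\vp_l}\to\omega_\vp$ in measure. The bound in $L^q$ gives convergence in $L^p$, and the Calder\'on--Zygmund estimate finishes the proof. The corresponding result for the real equation is due to De Philippis--Figalli~\cite{DF2}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
We use a staircase laminate, a device due to Faraco~\cite{F}. Write $x_j={\rm Re}\,z_j$ and take $\vp=4\psi(x_1,x_2)+{\rm const}$, so that $f=\sqrt{ab}\,\det({\rm Id}+D^2\psi)$. Let $q_0=\sqrt{a/b}$. It is enough to find $\psi\in C_c^\infty((0,1)^2)$ with $\int|D^2\psi|^p$ arbitrarily large and
\begin{equation}\label{adm}
{\rm Id}+D^2\psi>0,\qquad q_0<\det({\rm Id}+D^2\psi)<1/q_0.
\end{equation}

We recall the standard splitting step. Let $X=mY+(1-m)Y'$ with $0<m<1$, where $Y$ and $Y'$ are diagonal matrices differing only in the $j$-th entry. Let $O$ be a bounded open set and $\ep>0$. Then there is $\psi\in C_c^\infty(O)$ such that $X+D^2\psi$ stays within $\ep$ of the segment $[Y,Y']$, and equals $Y$ on an open set of measure at least $(m-\ep)|O|$.

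Indeed, choose a smooth $1$-periodic function $g$ such that $X+g''\,e_j\otimes e_j$ lies in $[Y,Y']$ and equals $Y$ on an interval of length close to $m$. Multiply $k^{-2}g(kx_j)$ by a cutoff function equal to $1$ on most of $O$, and take $k$ large.

Since $p>P_*=(1+q_0)/(1-q_0)$, we can choose $q\in(q_0,1)$ with $p>(1+q)/(1-q)$. For $1<r<1/q$ and $t>0$, we have
\begin{align*}
{\rm diag}\Big(t,\frac1t\Big)&=m_1\,{\rm diag}\Big(rt,\frac1t\Big)+(1-m_1)\,{\rm diag}\Big(qt,\frac1t\Big),\\
{\rm diag}\Big(rt,\frac1t\Big)&=m_2\,{\rm diag}\Big(rt,\frac1{rt}\Big)+(1-m_2)\,{\rm diag}\Big(rt,\frac1{qrt}\Big),
\end{align*}
where $m_1=(1-q)/(r-q)$ and $m_2=(1-qr)/(1-q)$. All matrices on these two segments are positive definite, with determinant in $[q,1/q]$. The function $r^pm_1m_2$ equals $1$ at $r=1$, and its derivative there is $p-(1+q)/(1-q)>0$. So we can fix $r$ and $m<m_1m_2$ with $r^pm>1$.

Start from ${\rm Id}$ on the unit square. Perform the two splittings for $t=1,r,\dots,r^{l-1}$, each time on the open set produced by the previous step. If the errors are small enough, the resulting $\psi$ satisfies \eqref{adm}. Moreover ${\rm Id}+D^2\psi={\rm diag}(r^l,r^{-l})$ on a set of measure at least $m^l$. Hence
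\[
\int|{\rm Id}+D^2\psi|^p\geq(r^pm)^l\to\infty.\qedhere
\]
\end{proof}

\end{document}
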